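# Small points on curves over function fields: how many there are and where they lie

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yamaki proved that a non-isotrivial curve of genus $g\ge 2$ over any function field has finitely many points of small Néron–Tate height. We prove that, in every characteristic, a ball of squared radius $c(\varepsilon)\,\omega_a^2/g$ contains at most $(2+\varepsilon)g+O_\varepsilon(1)$ points of the curve. The coefficient $2$ and the order of the radius are optimal. We also locate these points: all but $\varepsilon g+O_\varepsilon(1)$ of them are fixed by correspondences with exceptionally many fixed points. In particular, non-isotrivial smooth plane curves have only $o(g)$ small points.

## 1. Introduction

### 1.1. The Bogomolov conjecture and its uniform versions

Let $K$ be the function field of a polarized normal projective variety of positive dimension over an algebraically closed field $\Bbbk$. Let $C$ be a smooth projective curve of genus $g\ge2$ over $\overline K$. Let $\|\cdot\|$ be the Néron–Tate seminorm on its Jacobian attached to twice a symmetric theta divisor. For a divisor class $P$ of degree one, put
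$$B_C(P,r)=\{x\in C(\overline K): \|x-P\|\le r\}.$$

Yamaki [Ya, Theorem 1.2] showed that if $C$ is not isotrivial, then $B_C(P,r)$ is finite for some $r>0$. In characteristic zero and transcendence degree one, this was due to Cinkir [Ci], building on Zhang [Z2].

The conjecture for arbitrary subvarieties of abelian varieties was later proved in [GH], [CGHX] and [XY]. Uniform versions in all characteristics are due to Yuan [Yu] for curves in their Jacobians, and Lin, Lu and Yap [LLY] obtained uniform height gaps for general subvarieties.

The closest work to ours is that of Looper, Silberman and Wilms [LSW]. They bound the number of torsion points on $C$ by $16g^2+32g+124$, and they give a quadratic bound for the points of small height.

### 1.2. Main results

Let $\omega_a^2$ be Zhang's admissible self-intersection number of $C$, and let $\Delta\subset C\times C$ be the diagonal. For a curve $Y\subset C\times C$, let $d_Y$ be the sum of the degrees of its two projections, and put
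$$\beta_Y=\frac{Y\cdot\Delta}{(g-1)\,d_Y}.$$
We call a point $x\in C(\overline K)$ **$\beta$-special** if $(x,x)$ lies on an irreducible curve $Y\neq\Delta$ with $\beta_Y>\beta$. This notion does not involve heights. For instance, the graph of a hyperelliptic involution has $\beta_Y=(g+1)/(g-1)$.

**Theorem 1.1.** *For every $\varepsilon>0$ there are $c,\beta,N>0$, depending only on $\varepsilon$, with the following property. For every function field $K$, every non-isotrivial $C$, every $P$, and every $r$ with $r^2\le c\,\omega_a^2/g$:*

1. *$B_C(P,r)$ has at most $(2+\varepsilon)g+N$ points;*
2. *at most $\varepsilon g+N$ points of $B_C(P,r)$ fail to be $\beta$-special.*

**Corollary 1.2.** *Keep the notation of Theorem 1.1.*

1. *If $\pi:C\to\mathbb P^1$ is non-constant of degree at most $\beta(g-1)$, then all but $\varepsilon g+N$ points of $B_C(P,r)$ are ramification points of $\pi$.*
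2. *If $C$ is birational to a projective curve of degree at most $\beta(g-1)$, then $\#B_C(P,r)\le\varepsilon g+N$. This applies to all smooth plane curves of large degree.*

In characteristic different from $2$, the $2g+2$ Weierstrass points of a hyperelliptic curve lie in a ball of radius $0$. So the coefficient $2$ cannot be lowered, and the exception in Theorem 1.1(2) is needed. The order of the radius is also optimal: by Zhang's inequality of successive minima [Z1], the ball about a $(2g-2)$-th root of the canonical class is infinite once $r^2>2\omega_a^2/g$.

We do not make the constants explicit, and we do not decide whether $2g+O(1)$ is the true bound for $r=0$.

### 1.3. Idea

As in Vojta's proof of the Mordell conjecture [Vo], we construct a divisor $\Delta+Z$ on $C\times C$ of small degree and small height. It satisfies $Z\cdot\Delta=(2+o(1))g$. We show that $Z$ has multiplicity at least $1-o(1)$ at $(x,x)$ for most small points $x$, which gives (1).

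To do so, we split the Green function of each reduction graph into a short-range and a long-range part. If the multiplicity is too small, the product formula forces the graph to look like a rapidly growing tree near $x$, and such points contribute little to the short-range part. The long-range part is controlled by the Hodge index theorem on the components of $Z$.

For (2), a slope argument in the style of Bost [Bo] shows that almost every section vanishing to high order at half of the points has small height. The multiplicities just found must then be forced geometrically, by curves with $\beta_Y$ large.

### 1.4. Organization

Section 2 collects preliminaries, and Section 3 constructs the auxiliary divisor. Sections 4 and 5 treat the short-range and long-range parts. The main results are proved in Section 6.

## 2. Preliminary

### 2.1. Notation and convention

Restriction to the generic complete intersection curve of the base multiplies all heights by one positive factor and preserves non-isotriviality. We define $\omega_a^2$ through this reduction, and assume $K=\Bbbk(\mathfrak B)$ for a smooth projective curve $\mathfrak B$.

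Our inequalities are homogeneous under finite extensions, so we enlarge $K$ freely. Let $\mathcal X$ be the minimal regular model of $C$, assumed semistable. Let $\omega$ be its relative dualizing sheaf, and $F$ a fibre over a point of $\mathfrak B$.

We use standard potential theory on Berkovich curves and intersection theory of adelic divisors [Th], [CL]. At a place $v$, let $\Gamma_v\subset C_v^{\rm an}$ be the skeleton and $y\mapsto\bar y$ the retraction. Functions on $\Gamma_v$ are extended through the retraction. We write:

- $\ell$ for length, and $q(\xi)$ for the genus of a point $\xi$;
- $\mathcal K_v=\sum_\xi(2q(\xi)-2+\operatorname{val}\xi)\delta_\xi\ge0$ for the curvature of $\omega$;
- $i_v(y,y')$ for the length of the common part of the paths from $y$ and $y'$ to $\Gamma_v$;
- $\Lambda$ for the Laplacian, signed so that $\int\phi\,\Lambda\phi=E(\phi):=\int|\phi'|^2$.

Thus superharmonic means $\Lambda\phi\ge0$. Kernels are extended bilinearly to measures. **In a global formula, a local quantity written without $v$ is summed over all places.** The symbols $\ll$ and $\asymp$ have their usual meaning.

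For a symmetric effective $\mathbb Q$-divisor $T$ on $C\times C$, put $T(y)=p_{2*}p_1^*\delta_y$, computed on the normalized components. A component $C\times\{z\}$ contributes $\delta_z$, and a component $\{z\}\times C$ contributes nothing. Weil's inequality for effective correspondences on a curve of genus $g$ reads
$$|Y\cdot\Delta-d_Y|\le g\,d_Y.\tag{2.1}$$
Hence $0\le\beta_Y\le(g+1)/(g-1)$ for irreducible $Y\ne\Delta$, while $\beta_\Delta=-1$.

### 2.2. The admissible pairing

We recall the following facts from [Z1]. The admissible probability measure satisfies
$$g\mu_v=\sum_\xi q(\xi)\delta_\xi+\sum_j\alpha_j^2\,dy,$$
where $(\alpha_j)$ is an $L^2$-orthonormal basis of $H_1(\Gamma_v,\mathbb R)$. Its Green function $\mathsf g_v(y,y')=\mathsf g_v(\bar y,\bar y')+i_v(y,y')$ satisfies $\Lambda \mathsf g_v(y,\cdot)=\delta_y-\mu_v$ and $\mathsf g_v(y,\mu_v)=0$. The function $\rho_v(y)=\mathsf g_v(\bar y,\bar y)\ge0$ satisfies $\Lambda\rho_v=(2g-2)\mu_v-\mathcal K_v$.

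For distinct points $x,y$,
$$x\cdot y=\mathsf g(x,y),\qquad -x^2=\omega_a\cdot x=\omega\cdot x-\rho(x).$$
Every adelic divisor $D$ of degree zero has $D^2\le0$ (the Hodge index theorem), and $D^2=-\|D\|^2$ if $D$ is admissible.

Put $w=\omega_a^2$ and $e=\omega_a/(2g-2)$. Then $2g\,e\cdot x=\|x-e\|^2+e^2$. Since $w>0$ (see below), $e$ and $\omega$ are nef.

Zhang's invariant [Z2] is given by
$$4\varphi+\ell(\Gamma)=\int\rho\,\big((10g+2)\mu-\mathcal K\big)=(8g+4)\int\rho\,d\mu+E(\rho).$$
We use two theorems, valid in all characteristics:

- $\varphi\ge\ell(\Gamma)/39$, by Cinkir [Ci];
- $w\ge\frac{g-1}{2g+1}\varphi$, and $w>0$ for non-isotrivial $C$, by [LSW].

Together they give, with an absolute constant,
$$\ell(\Gamma)+g\int\rho\,d\mu+\int\rho\,d\mathcal K+E(\rho)+\omega^2+g\,\omega\cdot e\ll w.\tag{2.2}$$

On families of measures of mass zero on the graphs $\Gamma_v$, put $\langle m,m'\rangle=\mathsf g(m,m')$ and $|m|^2=\langle m,m\rangle$. Then $|\int\phi\,dm|\le E(\phi)^{1/2}|m|$. Write $\xi_y=\delta_{\bar y}-\mu$, so that $|\xi_y|^2=\rho(y)$.

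### 2.3. Clusters

The next lemma follows the method of [LSW], using the mean of $\rho$ in place of its supremum.

**Lemma 2.1.** *Let $W\subset B_C(P,r)$ have $s\ge4$ points, where $r^2\le w/(8g)$. Put $\overline W=\sum_{x\in W}\delta_{\bar x}$. Then $s\ll g$. Moreover $|\overline W-s\mu|^2$, $\|W-se\|^2$ and $\sum_W\rho(x)$ are all $\ll w$.*

*Proof.* Put $Q=\sum_W\|x-e\|^2\le\|W-se\|^2/s+sr^2$. Expanding $(W-se)^2$ gives
$$\sum_{x\ne y}x\cdot y=-\|W-se\|^2+\frac{s+g-1}{g}\,Q-\frac{s(s-1)\,w}{4g(g-1)}.$$
The left side is at least $|\overline W-s\mu|^2-\sum_W\rho(x)$. Hence
$$|\overline W-s\mu|^2+\tfrac14\|W-se\|^2+\frac{3s^2w}{16g^2}\le\sum_W\rho(x)+\Big(1+\frac sg\Big)sr^2.\tag{2.3}$$
By (2.2), $\sum_W\rho(x)\ll sw/g+w^{1/2}|\overline W-s\mu|$. Substituting this in (2.3) gives all the assertions. ∎

A **cluster** is a sequence of triples $(K,C,W)$ with $g\to\infty$ and $s=\#W\gg g$, such that $W$ lies in a ball of squared radius $o(w/g)$. The symbols $o$ and $\ll$ refer to this sequence. Subsequences, and subsets of size $\gg g$, are again clusters. By Lemma 2.1 and (2.3), a cluster satisfies
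$$\sum_W\rho(x)\asymp w,\qquad \max_{x\in W}\big(\|x-e\|^2+\omega_a\cdot x\big)=o(w/g).\tag{2.4}$$

### 2.4. Dirichlet systems

A **Dirichlet system** $S$ is a family of non-empty finite sets $S_v\subset\Gamma_v$ of points of type 2. Let $G_v\ge0$ be the Green function of $C_v^{\rm an}$ vanishing on $S_v$. Thus $\Lambda G_v(y,\cdot)=\delta_y-\nu_y$, where $\nu_y$ is the harmonic measure of $y$ on $S_v$.

Put $\sigma_v(y)=G_v(\bar y,\bar y)$. This is the effective resistance between $\bar y$ and $S_v$, so it is $1$-Lipschitz.

Let $p=\int\nu_y\,d\mu(y)$. It is the probability measure on $S$ nearest to $\mu$, and $|p-\mu|^2=G(\mu,\mu)$. Let $\Pi$ be the orthogonal projection onto the measures of mass zero on $S$. Then $\Pi\xi_y=\nu_y-p$, and $|m-\Pi m|^2=G(m,m)$. Put
$$H(y,y')=\langle\Pi\xi_y,\Pi\xi_{y'}\rangle,\qquad h(y)=H(y,y)\le\rho(y).$$
The splitting into short-range and long-range parts is
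$$\rho(y)=\sigma(y)+h(y)-2G(y,\mu)+G(\mu,\mu).\tag{2.5}$$

For $1\le L=o(g)$, we say that $S$ has **scale at most $L$** if $G(\mu,\mu)\ll Lw/g^2$. In that case $G(\overline W,\overline W)$ and $G(\mathcal K,\mathcal K)$ are $\ll Lw$, by Lemma 2.1 and (2.2). The Cauchy–Schwarz inequality, (2.4) and (2.5) then give
$$\sum_W\big(\omega\cdot x+G(x,\mathcal K)\big)\ll Lw,\qquad \omega\cdot x-\sigma(x)\le h(x)+o(w/g).\tag{2.6}$$

## 3. Divisors containing the diagonal

### 3.1. Auxiliary sections

An **auxiliary section** is a non-zero symmetric section $f$ of $(\omega\boxtimes\omega)^m(bF)$ on $\mathcal X\times_{\mathfrak B}\mathcal X$, with $b\ge 0$, whose order $t$ along $\Delta$ is positive. We put $\lambda=m/t$ and call $b/t$ the **twist**. On the generic fibre, write
$$T=\operatorname{div}(f)/t=\Delta+Z,\qquad k_x=\operatorname{mult}_{(x,x)}T.$$
Since $Z$ does not contain $\Delta$,
$$\sum_x(k_x-1)\le Z\cdot\Delta=(1+2\lambda)(2g-2).\tag{3.1}$$

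**Lemma 3.1.** *For $g$ large there is an auxiliary section with twist $0$ and $\lambda\le g^{-1/3}$.*

*Proof.* By Riemann–Roch on $\mathfrak B$, we have $h^0((\omega\boxtimes\omega)^m)\ge(2g-2)\omega^2m^3+o(m^3)$ as $m\to\infty$.

The leading coefficient of a section of order $j$ along $\Delta$ lies in $H^0(\mathcal X,\omega^{2m+j})$. Since $\omega$ is nef, vanishing to order $g^{1/3}m$ therefore imposes at most $\frac16(2+g^{1/3})^3\omega^2m^3+o(m^3)$ conditions. For large $g$ a non-zero solution exists. Multiply it by its transpose. ∎

### 3.2. A Jensen inequality

Put $U_v=-t^{-1}\log\|f\|_v\ge0$. We evaluate it at pairs of non-classical points by means of the tensor product seminorm. The Poincaré–Lelong formula gives $\Lambda U_v(y,\cdot)=T(y)-\lambda\mathcal K_v$. Given a Dirichlet system, put
$$\widehat U_v(y,y')=U_v(y,y')+\lambda G_v(y,\mathcal K_v)+\lambda G_v(y',\mathcal K_v).$$
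Off $S_v$ we have $\Lambda\widehat U_v(y,\cdot)=T(y)$. The minimum principle gives
$$\widehat U_v(y,\cdot)\ge G_v(T(y),\cdot).\tag{3.2}$$

Fix a point $x$, and expand $f$ at $(x,x)$ in a local parameter. Call $(i,j)$ an *exponent* if the monomial $X^{ti}Y^{tj}$ occurs. Let $N(\alpha,\alpha')$ be the minimum of $i\alpha+j\alpha'$ over all exponents, so that $N(1,1)=k_x$.

An exponent is *extremal* if it attains this minimum for some $\alpha,\alpha'>0$. Its coefficient $a$ is then a well-defined non-zero element of the fibre of $\omega^{2m+t(i+j)}(bF)$ at $x$. Put
$$\gamma_v^{ij}(x)=-t^{-1}\log\|a\|_v-(i+j)\sigma_v(x)+2\lambda G_v(x,\mathcal K_v).$$
By the product formula,
$$\gamma^{ij}(x)=(i+j)\big(\omega\cdot x-\sigma(x)\big)+2\lambda\big(\omega\cdot x+G(x,\mathcal K)\big)+b/t.\tag{3.3}$$

**Lemma 3.2.** *Fix $v$, and put $\theta=G_v(x,\cdot)$.*

1. *For $y,y'\in\Gamma_v$ we have $\widehat U_v(y,y')\ge N(\theta(y),\theta(y'))$.*
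2. *Let $\nu_1,\nu_2$ be the harmonic measures of $x$ on two closed subgraphs containing $S_v$. For every extremal exponent,*
$$\widehat U_v(\nu_1,\nu_2)\le\gamma_v^{ij}(x)+i\int\theta\,d\nu_1+j\int\theta\,d\nu_2.$$
*In particular $\gamma_v^{ij}(x)\ge0$.*

*Proof.* (1) Choose an $\mathcal O_v$-basis $(s_l)$ of the integral sections of $\omega^m$ whose orders $n_l$ at $x$ are distinct. Write $f=\sum a_{ll'}s_l\otimes s_{l'}$, with $|a_{ll'}|\le1$.

The products have distinct leading monomials. So $a_{ll'}\neq0$ implies $n_l\alpha+n_{l'}\alpha'\ge tN(\alpha,\alpha')$. By the minimum principle, $-\log\|s_l\|+mG_v(\cdot,\mathcal K_v)\ge n_l\theta$. The ultrametric inequality now gives (1).

(2) Let $\theta_l=\theta-G_v(\nu_l,\cdot)$ be the Green function of $x$ relative to the $l$-th subgraph. Choose large $\alpha_1,\alpha_2$ with $N(\alpha_1,\alpha_2)=i\alpha_1+j\alpha_2$. Let $y_l$ be the point between $\bar x$ and $x$ where $\theta_l=\alpha_l$.

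On the normalized components of $T$, put $u_l=\min(p_l^*\theta_l/\alpha_l,1)$ and $u=\min(u_1,u_2)$. Let $E_T$ be the Dirichlet form, summed over the components with their coefficients.

At every point one of $u_1-u$ and $u_2-u$ vanishes. Hence $E_T(u)=E_T(u,u_1)+E_T(u,u_2)-E_T(u_1,u_2)$. Since $\alpha_l\Lambda u_l=p_l^*(\delta_{y_l}-\nu_l)$, this gives
$$\alpha_1\alpha_2E_T(u)=\alpha_1\int_Tu_1\,p_2^*\delta_{y_2}+\alpha_2\int_Tu_2\,p_1^*\nu_1=\widehat U_v(y_1,y_2)-\widehat U_v(\nu_1,\nu_2).$$

The function $\min_l(p_l^*\theta_l/\alpha_l)$ is superharmonic where it is positive. On a branch of $T$ through $(x,x)$ with ramification indices $d_1,d_2$, it has a pole of mass $\min(d_1/\alpha_1,d_2/\alpha_2)$. By additivity of Newton polygons, these masses add up to $N(\alpha_1,\alpha_2)/(\alpha_1\alpha_2)$. The flux through each positive level is at least this sum. Integrating over the levels in $(0,1)$ gives $\alpha_1\alpha_2E_T(u)\ge i\alpha_1+j\alpha_2$.

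Cauchy's inequality gives $\widehat U_v(y_1,y_2)\le\gamma_v^{ij}(x)+i\theta(y_1)+j\theta(y_2)$. Since $\theta(y_l)=\alpha_l+\int\theta\,d\nu_l$, assertion (2) follows. ∎

**Remark 3.3.** The proof uses neither the symmetry of $f$ nor its vanishing along $\Delta$. So $\gamma_v^{ij}(x)\ge0$ holds for every non-zero integral section, with $t$ replaced by $1$.

## 4. Points of multiplicity less than two

Until Proposition 4.4 we fix a place and omit it from the notation.

### 4.1. The action on chains

**Lemma 4.1.**

1. *Let $I$ be a sum of oriented arcs in $\Gamma$ with disjoint interiors. Suppose that, for every $y\in I$, the measure $Z(y)$ gives mass at most $1-\eta'$ to the points retracting into $I$. Then $\eta'\ell(I)\le\widehat U(\partial I,\partial I)$.*
2. *If $\xi\in\Gamma$ has positive genus, then $Z(\xi)(\{\xi\})\ge1$.*

*Proof.* (1) For a path $I$ from $a$ to $b$, let $T_*I$ be the retraction to $\Gamma$ of the chain $p_{2*}p_1^*I$. Compare it with the gradient of $U(b,\cdot)-U(a,\cdot)$.

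Both chains have coefficients in $t^{-1}\mathbb Z$, and they have the same boundary. Their difference therefore lies in $t^{-1}H_1(\Gamma,\mathbb Z)$. It is the orthogonal projection of $T_*I$ onto the cycles, so it varies continuously as $b$ moves along $I$. It vanishes for $b=a$, hence always. By linearity, every chain satisfies
$$(T_*I,I)_{L^2}=\widehat U(\partial I,\partial I).$$

For $I$ as in the statement, the left side is $\ell(I)+\int\pm d_1d_2$. The integral runs over the part of $Z^{\rm an}$ whose two projections retract into $I$, and $d_l$ is the speed of the $l$-th retracted projection. A non-zero speed equals the local degree. So the hypothesis and symmetry give $\int d_l^2\le(1-\eta')\ell(I)$. Apply the Cauchy–Schwarz inequality.

(2) Let $C_\xi$ be the residue curve, of genus $q>0$. The reduction of a suitable scalar multiple of $f$ to $C_\xi\times C_\xi$ has divisor $t\Delta+\widetilde Z$ plus fibres. Here $\widetilde Z$ is effective and $d_{\widetilde Z}=2t\,Z(\xi)(\{\xi\})$. This divisor is linearly equivalent to a sum of fibres. Hence $\widetilde Z\cdot\Delta-d_{\widetilde Z}=2qt$, and (2.1) for $C_\xi$ gives the claim. ∎

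### 4.2. The graph near a point

Fix $\eta\in(0,1)$, and put $c_0=(1-\eta/8)^{1/2}$. For a point $x$ with $k_x\le2-\eta$, choose exponents attaining $N(1,1)$ and $N(1,c_0)$. Both satisfy $i+j\le2$. Let $\gamma(x)$ be the sum of the two corresponding numbers $\gamma^{ij}(x)$.

We call $dy/\sigma(y)$ the **$\sigma$-metric** on $\Gamma\setminus S$. The function $\log\sigma$ is $1$-Lipschitz for this metric. So is $\log\theta$ where $\theta>0$, because the minimum principle gives $\theta(y')\ge\theta(y)G(y,y')/\sigma(y)$. Note also that $\theta\le\sigma$ on $\Gamma$.

**Lemma 4.2.** *There is $C_1=C_1(\eta)$ such that for every $R$ there is $\varepsilon_0=\varepsilon_0(\eta,R)>0$ with the following property. Suppose that $k_x\le2-\eta$, $\sigma(x)>0$ and $\gamma(x)\le\varepsilon_0\sigma(x)$. Let $\mathcal B$ be the $\sigma$-ball of radius $R$ about $\bar x$.*

*Then $\mathcal B$ contains no point of positive genus and no circle of $\sigma$-length at most $R$. Every arc $I\subset\mathcal B$ of $\sigma$-length at most $R$, with ends $a,b$, satisfies*
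$$\ell(I)\le C_1\big(\sigma(a)+\sigma(b)\big).$$

*Proof.* Rescale so that $\sigma(x)=1$, and write $k=k_x$. On $\mathcal B$, both $\theta$ and $\sigma$ lie in $[e^{-R},e^R]$. In this proof $o(1)$ refers to $\varepsilon_0\to0$.

*Step 1: a mass bound.* Let $y\in\mathcal B$ and $0\le\tau<\theta(y)$. Let $\nu$ be the harmonic measure of $x$ on $\{\theta\le\tau\}\cup\{y\}$. It is supported on $\{\theta=\tau\}\cup\{y\}$, and its mass at $y$ is $q\ge(\theta(y)-\tau)/\sigma(y)$.

By Lemma 3.2(1), $\widehat U\ge k\tau$ on the support of $\nu\otimes\nu$. So Lemma 3.2(2) gives
$$q\big(\widehat U(y,\nu)-k\tau\big)\le\widehat U(\nu,\nu)-k\tau\le kq(\theta(y)-\tau)+\gamma(x).$$
Thus $\widehat U(y,\nu)\le k\theta(y)+\gamma(x)/q$.

For $\tau=0$ we have $q=\theta(y)/\sigma(y)$, and we obtain
$$\widehat U(y,y)\le k\sigma(y)+o(1)\le2\sigma(y).\tag{4.1}$$
For $\tau=c_0^2\theta(y)$, we use (3.2) and the inequality $G(\nu,\cdot)\ge\min(\theta,\tau)$. They give $T(y)\{\theta\ge\tau\}\le k/c_0^2+o(1)$. Hence
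$$Z(y)\{\theta\ge c_0^2\theta(y)\}\le1-\eta/2.\tag{4.2}$$
By Lemma 4.1(2), $\mathcal B$ has no point of positive genus.

*Step 2: thin sets.* Call a subset of $\mathcal B$ *thin* if $\min\theta\ge c_0^2\max\theta$ on it. By (4.2), Lemma 4.1(1) applies to chains with thin support, with $\eta'=\eta/2$. So there is no thin circle. By (4.1), a thin arc satisfies
$$\ell(I)\le(4/\eta)\big(\sigma(a)+\sigma(b)\big).\tag{4.3}$$

*Step 3: general arcs and circles.* Let $I\subset\mathcal B$ have $\sigma$-length at most $R$, so that $\ell(I)\le Re^R$. The values taken by $\theta$ at points of $I$ where $|\theta'|<a_0$ form a set of measure at most $a_0Re^R$.

Fix $a_0=a_0(\eta,R)$ small. We can then choose levels $\tau_j=\tau_0c_0^j$, $j\in\mathbb Z$, that avoid this set and the values of $\theta$ at the vertices and at $\bar x$.

The harmonic measure on $\{\theta\le\tau_j\}$ gives mass $|\theta'(y)|$ to each point $y$ of level $\tau_j$. By both parts of Lemma 3.2,
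$$\widehat U(y,y')=N(\theta(y),\theta(y'))+O(\gamma(x)/a_0^2)\tag{4.4}$$
whenever $y,y'\in I$ lie on equal or consecutive levels. In particular, $\sigma(y)\le\widehat U(y,y)\le2\tau_j$ for $y\in I$ of level $\tau_j$.

Suppose that two subarcs $I_1,I_2$ cross the same band $\{\tau_{j+1}\le\theta\le\tau_j\}$. Orient both upwards. The chain $I_1-I_2$ has thin support, and by (4.4) the value of $\widehat U$ on its boundary is $o(1)$. Its length is at least $2(1-c_0)e^{-R}$. This contradicts Lemma 4.1(1).

So each band is crossed at most once. A circle would therefore cross no band and be thin, which is impossible.

If $I$ is an arc, cut it at the ends of its crossings. All the pieces are thin. If $\tau_j$ is the top of the highest band crossed, then one end of $I$ has $\sigma\ge\theta>\tau_{j+1}$. Summing (4.3) over the pieces, and then summing the geometric series of levels, gives the assertion. ∎

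### 4.3. The short-range estimate

**Lemma 4.3.** *For every $\varepsilon>0$ there is $\varepsilon_0=\varepsilon_0(\eta,\varepsilon)>0$ with the following property. Let $W_1$ be a finite set of points with $k_x\le2-\eta$ and $\gamma(x)\le\varepsilon_0\sigma(x)$. Then there is a function $\phi\ge0$ on $\Gamma$ with $\phi=\sigma$ on $\overline{W}_1$ and*
$$E(\phi)+g\int\phi\,d\mu\le\varepsilon\,\ell(\Gamma).$$

*Proof.* We may discard the points with $\sigma(x)=0$. Put $R_0=4C_1$, and take $\varepsilon_0$ from Lemma 4.2 for the radius $R+R_0$, with $R$ large. Let $X_u$ be the closed $u$-neighbourhood of $\overline W_1$ in the $\sigma$-metric.

Parametrize an arc or circle $I\subset X_R$ of $\sigma$-length greater than $R_0$ by $\sigma$-length. Lemma 4.2 gives
$$\int_\tau^{\tau+R_0}\sigma\le C_1\big(\sigma(\tau)+\sigma(\tau+R_0)\big).$$
Integrate over $\tau$. For a circle we get $R_0\ell(I)\le2C_1\ell(I)$, which is absurd. For an arc we get $\ell(I)\le2e^{R_0}(\sigma(a)+\sigma(b))$. Thus $X_R$ is a forest, and all its arcs satisfy $\ell(I)\le C_2(\sigma(a)+\sigma(b))$ with $C_2=C_2(\eta)$.

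Points of genus zero have valence at least two in $\Gamma$. So for $0<u\le R$, the leaves of $X_u$ are at distance exactly $u$ from $\overline W_1$. In each tree, the arcs joining cyclically consecutive leaves cover every edge twice. Therefore, for almost every $u$,
$$\ell(X_u)\le C_2\sum_{\text{leaves}}\sigma\le C_2\,\frac{d}{du}\ell(X_u).$$
It follows that $\ell(X_1)\le e^{-(R-1)/C_2}\ell(\Gamma)$.

Put $\phi=\sigma\cdot(1-\operatorname{dist}_\sigma(\cdot,\overline W_1))_+$. It is supported on $X_1$ and has $|\phi'|\le2$. So $E(\phi)\le4\ell(X_1)$.

A general superlevel set of $\phi$ is a forest without points of positive genus. If it has $n$ boundary points, then the restrictions of cycles to it span a space of dimension at most $n$. So its $g\mu$-measure is at most $n$. The coarea formula gives $g\int\phi\,d\mu\le\int|\phi'|\le2\ell(X_1)$. Now take $R$ large. ∎

**Proposition 4.4.** *Let $W$ be a cluster. Let $S$ have scale at most $L$ and satisfy $\sum_Wh(x)=o(w)$. Let $f$ be an auxiliary section with twist $o(w/g)$ and $\lambda L\to0$. Then there is no fixed $\eta>0$ such that $k_x\le2-\eta$ for all $x\in W$.*

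*Proof.* Suppose there is. By (3.3) and (2.6), $\sum_W\gamma(x)=o(w)$. At each place, apply Lemma 4.3 to the points with $\gamma_v(x)\le\varepsilon_0\sigma_v(x)$. Then
$$\sum_W\sigma(x)\le\varepsilon_0^{-1}\sum_W\gamma(x)+s\int\phi\,d\mu+E(\phi)^{1/2}|\overline W-s\mu|\ll o(w)+\varepsilon^{1/2}w.$$
As $\varepsilon$ is arbitrary, (2.5) gives $\sum_W\rho(x)=o(w)$. This contradicts (2.4). ∎

## 5. The long-range estimate

In this section $f$ is the section of Lemma 3.1. Write $Z=\sum z_YY$, and put
$$Z'=\sum_{Y\text{ not a fibre}}z_Y\beta_Y\,Y.$$
This divisor is symmetric, and $Z'\le\frac{g+1}{g-1}Z$. By (3.1), its degree $d$ over either factor satisfies $d\le1+2\lambda$.

**Proposition 5.1.** *Let $W$ be a cluster such that $\operatorname{mult}_{(x,x)}Z'\le1-\eta$ for all $x\in W$, where $\eta>0$ is fixed. For any $L\to\infty$ there is a Dirichlet system of scale at most $L$ with $\sum_Wh(x)=o(w)$.*

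*Proof.* We may assume $L\le g^{1/100}$. Put $e_l=p_l^*e$. For a Dirichlet system, let $\Delta_G$ denote $\Delta$ with the Green functions $G_v$.

**Step 1: the height of $T$.** Intersecting $\operatorname{div}f$ with $e_1e_2$ gives
$$U(\mu,\mu)+e_1\cdot e_2\cdot T=2\lambda\,\omega\cdot e\ll\lambda w/g,\tag{5.1}$$
and both terms on the left are non-negative.

Let $f_\Delta$ be the leading coefficient of $f$ along $\Delta$, and put $V=-t^{-1}\log\|f_\Delta\|$. Then
$$e\cdot Z|_\Delta+\int V\,d\mu=(1+2\lambda)\,\omega\cdot e.$$
Cauchy's inequality gives $U_v(y,y)\le V_v(y)$ on $\Gamma_v$.

For a general classical point $y$, the minimum principle gives $U_v(y,\cdot)+\lambda G_v(\mathcal K_v,\cdot)\ge G_v(T(y),\cdot)$. Letting the variable tend to $y$, we get $V_v(y)+\lambda G_v(\mathcal K_v,y)\ge G_v(Z(y),y)$. Extend this by continuity and integrate against $\mu$. For systems of scale at most $L$ we conclude that
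$$\int U(y,y)\,d\mu\ll w/g,\qquad \Delta_G\cdot e_l\cdot Z\ll w/g.\tag{5.2}$$

**Step 2: two nested systems.** Let $J\to\infty$ so slowly that the numbers $L_j=J^{10^j}$ satisfy $JL_{J+1}\le L$. At each place, choose a sequence of independent $\mu_v$-distributed points. For $1\le j\le J+1$, let $S_j$ consist of the first $n_j=\lceil g/L_j\rceil$ of them.

The expected squared distance from their empirical measure to $\mu$ is $n_j^{-1}\int\rho\,d\mu$. By (2.2), (5.2) and Markov's inequality, we can arrange for all $j$ that
$$S_j\text{ has scale at most }JL_j,\qquad \sum_{y\in S_j}U(y,y)\ll Jw/L_j.$$
After a small perturbation, the points are of type 2.

The sums $\sum_Wh_j(x)$ decrease with $j$ and are $\ll w$. So for some $j$, the systems $S=S_j\supset S'=S_{j+1}$ satisfy
$$\sum_W|\Pi\xi_x-\Pi'\xi_x|^2=\sum_W\big(h(x)-h'(x)\big)=o(w).\tag{5.3}$$
Here and below, $G',H',h',\Pi',\nu',p',\sigma'$ refer to $S'$. Put $M=L_j$ and $M'=M^{10}$.

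By superharmonicity and (5.1), $U(p',p')\le U(\mu,\mu)+2\lambda G'(\mathcal K,\mu)\ll w/M'$.

**Step 3: a lower bound for a self-intersection number.** We use the regular model of the product, as in [Z2]. After a ramified base change, the components of the fibres of $\mathcal X$ are smooth, the points of $S'$ are vertices, and the edges are as short as we please in the original normalization.

Let $\mathcal Y$ be the blow-up of $\mathcal X\times_{\mathfrak B}\mathcal X$ at its ordinary double points. Its vertical components are exceptional quadrics $Q$, and blow-ups $A_{\xi\xi'}$ of the surfaces $C_\xi\times C_{\xi'}$.

For the strict transform $D$ of $\Delta$ or of a vertical component, put $D^*=D+\frac12\sum Q$, summing over the quadrics that meet $D$. Each such intersection is a line, and $Q|_Q=\mathcal O(-1,-1)$. So $D^*|_Q$ has bidegree of the form $(u,-u)$.

For $a\in\{0,1\}$ and $\kappa\ge1$, put
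$$\mathcal M=a\Delta^*+\sum_{v,\xi,\xi'}(aG_v'+\kappa H_v')(\xi,\xi')\,A_{\xi\xi'}^*.$$
As the edges shrink, the Green functions of $\mathcal M$ converge uniformly to $aG'_v+\kappa H'_v$.

We have $\mathcal M^2\cdot Q\le0$. The degree of $\mathcal M$ on a general curve $C_\xi\times\{\mathrm{pt}\}$ in $A_{\xi\xi'}$ is
$$m(\xi,\xi')=(a-\kappa)\,\nu'_{\xi'}(\xi)+\kappa\,p'(\xi),$$
which vanishes unless $\xi\in S'_v$. The Castelnuovo–Severi inequality gives $\mathcal M^2\cdot A_{\xi\xi'}\le2m(\xi,\xi')m(\xi',\xi)$.

The vertical part of $\operatorname{div}(f)/t$ is effective, with coefficient $U_v(\xi,\xi')$ along $A_{\xi\xi'}$. Its intersection with $\mathcal M^2$ is therefore at most
$$2\kappa^2\Big(\sum_{y\in S'}U(y,y)+U(p',p')\Big)\ll\kappa^2Jw/M'.$$

Next, push $\mathcal M^2$ forward by $p_1$, computing over the smooth locus of $\mathcal X$. This gives
$$\mathcal M^2\cdot p_1^*\omega=-a\,\omega^2+\int\big(a\sigma'+2a\kappa h'-\kappa^2h'\big)\,d\mathcal K\ge-O(\kappa^2w).$$
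The divisor $\operatorname{div}(f)/t$ has class $\lambda(p_1^*\omega+p_2^*\omega)$, and $\lambda\le1/M'$. We conclude that
$$\mathcal M^2\cdot T\ge-O(\kappa^2Jw/M').\tag{5.4}$$

**Step 4: the Hodge index theorem.** Put $\Psi(y)=H'(y,Z'(y))$.

For $a=0$ and $\kappa=1$, the number $-\mathcal M^2\cdot T$ is a Dirichlet energy on $T$. By lower semicontinuity, (5.4) gives $E_T(H')\ll Jw/M'$. Restricting to $\Delta$, and pushing forward from $Z'$, we get
$$E(h')+E(\Psi)\ll Jw/M'.\tag{5.5}$$

Now take $a=1$, and put $\Omega=e_1+e_2$. On each component $Y$ of $T$, including $\Delta$, the class $\mathcal M-(g-1)\beta_Y\Omega$ has degree zero. Since $\Omega$ is nef, the Hodge index theorem gives
$$\mathcal M^2\cdot Y\le(2g-2)\,\beta_Y\,\mathcal M\cdot\Omega\cdot Y.$$
Sum over $T$, and let the edges shrink.

For $Y\neq\Delta$ we have $\Delta_{G'}\cdot\Omega\cdot Y\ge0$. Also $-\Delta_{G'}\cdot\Omega\cdot\Delta\le2\,\omega\cdot e$. So by (5.2), $\Delta_{G'}$ contributes at most $O(w)$ to the right side. The contribution of $\kappa H'$ is $2\kappa(2g-2)\int(\Psi-h')\,d\mu$. Fibres add nothing to it, because $H'(y,\mu)=0$.

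Taking $\kappa=\sqrt{M'}$ in (5.4), we obtain
$$g\int(\Psi-h')\,d\mu\ge-o(w).\tag{5.6}$$

**Step 5: the multiplicities of $Z'$.** For adelic divisors on $C$, put $\mathbf B(D,D')=p_1^*D\cdot p_2^*D'\cdot Z'$. Let $\hat x$ be the point $x$ with the Green functions $G_v(x,\cdot)$. Its curvature is $\nu_x$, and $\hat x^2=\sigma(x)-\omega\cdot x$. We claim that
$$\mathbf B(\hat x,\hat x)\ge\operatorname{mult}_{(x,x)}(Z')\,\hat x^2.\tag{5.7}$$

Work on the normalization of a component $Y$. Put $D_l=p_l^*\hat x$ and $D=\min(D_1,D_2)$, taking minima both of divisors and of Green functions. The degree $n$ of $D$ is $\operatorname{mult}_{(x,x)}Y$.

- We have $(D_1-D)\cdot(D_2-D)=0$. Indeed, the two divisors are disjoint, and each Green function vanishes where the other is positive.
- We have $D\cdot D_l=n\hat x^2$. Indeed, the Green function of $D$ vanishes on the support of the curvature of $D_l$.
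- We have $D^2\le n\hat x^2$. Indeed, $D$ has height at most $\hat x^2$ at each of its points. Its curvature is non-positive where its Green function is positive, since a minimum of harmonic functions is superharmonic.

Hence $D_1\cdot D_2=2n\hat x^2-D^2\ge n\hat x^2$, which proves (5.7).

We now estimate the left side of (5.7). The divisor $Z'$ acts by $p_{2*}p_1^*$ on adelic divisors and, after retraction, on measures. In degree zero this action has norm at most $d$, by the Cauchy–Schwarz inequality.

The class $Z'e$ is nef. So (5.1) gives
$$-(Z'e-de)^2\le2d\,\mathbf B(e,e)\ll\lambda w/g.\tag{5.8}$$
In particular, $\zeta=Z'\mu-d\mu$ satisfies $|\zeta|^2\ll\lambda w/g$.

Write $\hat x=e+\chi_x+c_xF$, with $\chi_x\cdot e=0$. Then $c_x=e\cdot x+G(x,\mu)-e^2$, so $\sum_W|c_x|=o(w)$.

The class $\chi_x$ is the orthogonal sum of an admissible extension of $x-e$ and a function with curvature $\nu_x-\mu$. Hence $-\sum_W\chi_x^2\ll w$, and
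$$\mathbf B(\chi_x,\chi_x)\le d\,\|x-e\|^2-\langle\nu_x-\mu,Z'(\nu_x-\mu)\rangle.$$
By (5.8), the terms $\mathbf B(e,e)$ and $\mathbf B(e,\chi_x)=(Z'e-de)\cdot\chi_x$ contribute $O(\lambda^{1/2}w)$ in total over $W$. So (5.7), (2.4), (2.6) and the hypothesis give
$$\Sigma:=\sum_W\langle\nu_x-\mu,Z'(\nu_x-\mu)\rangle\le(1-\eta)\sum_Wh(x)+o(w).\tag{5.9}$$

**Step 6: comparison.** Put $\nu_W=\sum_W\nu_x$. Both $|\nu_W-s\mu|^2$ and $|\nu_W-\overline W|^2$ are $\ll JMw$. From $\Psi(y)=\langle\Pi'\xi_y,Z'\xi_y+\zeta\rangle$ and $\int\Pi'\xi_y\,d\nu_x(y)=\Pi'\xi_x$, we get
$$\int\Psi\,d\nu_x=\langle\Pi'\xi_x,Z'(\nu_x-\mu)\rangle+\langle\Pi'\xi_x,\zeta\rangle+\int\langle\Pi'(\xi_y-\xi_x),Z'\xi_y\rangle\,d\nu_x(y).$$

Sum over $W$. The first terms give $\Sigma+o(w)$, by (5.3) and because $s|p-\mu|^2=o(w)$. The second terms give $O(\lambda^{1/2}w)$. By (5.5) and (2.2), the third terms are bounded by
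$$d\,\Big(\int h'\,d(\nu_W-\overline W)\Big)^{1/2}\Big(\int\rho\,d\nu_W\Big)^{1/2}\ll\big(J^{3/2}M/\sqrt{M'}\big)^{1/2}w=o(w).$$
Using (5.5), (5.6) and (5.3), we find
$$\Sigma=s\int\Psi\,d\mu+o(w)\ \ge\ s\int h'\,d\mu-o(w)=\sum_Wh(x)-o(w).$$
Together with (5.9), this gives $\eta\sum_Wh(x)=o(w)$. ∎

## 6. Proofs of the main results

Suppose that one assertion of Theorem 1.1 fails for some $\varepsilon$. Then it has counterexamples with $c\to0$, $\beta\to0$ and $N\to\infty$. By Lemma 2.1, $g\to\infty$, and the points being counted form a cluster $W$.

### 6.1. The number of small points

*Proof of Theorem 1.1(1).* Here $\#W\ge(2+\varepsilon)g$. Take $f$ from Lemma 3.1, and fix $\eta$ small in terms of $\varepsilon$. By (3.1), at least $\varepsilon g/2$ points of $W$ have $k_x\le2-\eta$. Replace $W$ by the set of these points.

For large $g$, they satisfy $\operatorname{mult}_{(x,x)}Z'\le1-\eta/2$. Proposition 5.1, with $L=g^{1/100}$, then gives a Dirichlet system that contradicts Proposition 4.4. ∎

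### 6.2. The location of small points

*Proof of Theorem 1.1(2).* Here every irreducible $Y\ne\Delta$ through a point $(x,x)$ with $x\in W$ satisfies $\beta_Y\le\beta\to0$.

Take the section of Lemma 3.1. By (3.1), we may discard half of $W$ and assume that $k_x\ll1$ on $W$. Then $\operatorname{mult}_{(x,x)}Z'\to0$.

Choose integers $n\to\infty$ with $n\beta\to0$ and $n\le g^{1/4}$. By Proposition 5.1, there is a system $S$ of scale at most $L=\sqrt n$ with $\sum_Wh(x)=o(w)$. Let $W_0$ be one half of $W$. For each member of the sequence, we now let a parameter $m$ tend to infinity.

*Step 1: almost all sections are small.* Let $\mathcal E$ be the direct image of $(\omega\boxtimes\omega)^m$ on $\mathfrak B$. Let $\mathcal H\subset\mathcal E$ be the subbundle of sections with multiplicity at least $mn$ at $(x,x)$ for all $x\in W_0$.

Filter $\mathcal E/\mathcal H$ by the multiplicities, one point at a time. By Remark 3.3, the piece of order $j<mn$ at $x$ embeds in a sum of $j+1$ copies of a line bundle of degree at most
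$$j\big(\omega\cdot x-\sigma(x)\big)+2m\big(\omega\cdot x+G(x,\mathcal K)\big).$$
By (2.6), $\deg(\mathcal E/\mathcal H)\le\alpha^2m^3n^3w$, where $\alpha>0$ is independent of $m$ and tends to $0$ along the sequence.

Put $b=\lceil\alpha mnw/g\rceil$. Let $\mathcal H_1$ be the part of the Harder–Narasimhan filtration of $\mathcal H$ with slopes at least $2g(\mathfrak B)-b$. Its twist by a divisor of degree $b$ is globally generated.

Since $\omega\boxtimes\omega$ is nef, $h^1(\mathcal E)=O(m^2)$ by [Ko, VI.2.15]. So every quotient of $\mathcal E$ has degree at least $-O(m^2)$. Applying this to $\mathcal E/\mathcal H_1$ gives, for large $m$,
$$\operatorname{rank}(\mathcal H/\mathcal H_1)\le2\alpha gm^2n^2.\tag{6.1}$$

*Step 2: small sections vanish at further points.* Let $f_m$ be a general global section of $\mathcal H$ twisted by $b$ times a point. Its multiplicity at each $(x,x)$, $x\in W$, is at most that of any non-zero element of the generic fibre of $\mathcal H_1$. Let $t_m$ be its order along $\Delta$.

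As in (3.1), $\#W_0\,(mn-t_m)\le(t_m+2m)(2g-2)$. So $t_m\gg mn$. The product of $f_m$ with its transpose is thus an auxiliary section with $\lambda\ll1/n$ and twist $o(w/g)$, uniformly for large $m$.

It follows that, for large $g$ and all large $m$, the section $f_m$ has multiplicity at least $\frac32t_m$ at half of the points of $W\setminus W_0$. Otherwise we could choose an offending $m$ for infinitely many members of the sequence, and contradict Proposition 4.4.

Pass to a subsequence of $m$ along which this half is a fixed set $W_1$ and $t_m/m\to t_\infty\gg n$. Choose a rational number $\kappa$ with $\frac54t_\infty<\kappa<\frac32t_\infty$.

*Step 3: the Zariski decomposition.* Let $A$ be the class of $\omega\boxtimes\omega$ on $C\times C$. Blow up the points $(x,x)$ for $x\in W_0\cup W_1$, with exceptional curves $\mathsf E_x$. Put
$$D_0=A-n\sum_{W_0}\mathsf E_x,\qquad D_1=D_0-\kappa\sum_{W_1}\mathsf E_x.$$
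By Step 2, the generic fibre of $\mathcal H_1$ lies in $H^0(mD_1)$. So (6.1) gives
$$\operatorname{vol}D_1\ge\operatorname{vol}D_0-o(gn^2)\ge A^2-O(gn^2)>0.\tag{6.2}$$

Write the positive part of $D_1$ as $A-\mathcal N-\sum a_x\mathsf E_x$, where $\mathcal N=\sum n_YY$ is the image in $C\times C$ of the negative part. Then $A-\mathcal N$ is nef and $a_x\ge0$. Moreover $a_x+\operatorname{mult}_{(x,x)}\mathcal N$ is at least $n$ on $W_0$ and at least $\kappa$ on $W_1$. The sections $f_m$ show that $n_\Delta\le t_\infty\le\frac45\kappa$.

By (6.2),
$$(2g-2)\sum n_Yd_Y=A\cdot\mathcal N\le A^2-(A-\mathcal N)^2\ll gn^2.$$
Since the points of $W_1$ are not $\beta$-special,
$$\sum_{W_1}\operatorname{mult}_{(x,x)}(\mathcal N-n_\Delta\Delta)\le\beta g\sum n_Yd_Y\ll\beta gn^2=o(gn).$$
Hence $\sum_{W_1}a_x\gg gn$, and so $\sum_{W_1}a_x^2\gg gn^2$.

Finally, count the sections of multiples of $A-\mathcal N$ with multiplicities proportional to $a_x$ at the points of $W_0$. This gives
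$$\operatorname{vol}D_0\ge(A-\mathcal N)^2-\sum_{W_0}a_x^2=\operatorname{vol}D_1+\sum_{W_1}a_x^2,$$
which contradicts (6.2). ∎

### 6.3. Consequences

*Proof of Corollary 1.2.* The divisor $C\times_{\mathbb P^1}C$ contains $\Delta$, and its intersection number with any curve $Y$ is $(\deg\pi)\,d_Y$. If an irreducible curve $Y$ is not one of its components, it follows that $\beta_Y\le\deg\pi/(g-1)\le\beta$. So for a $\beta$-special point $x$, the point $(x,x)$ lies on two components of $C\times_{\mathbb P^1}C$, and $\pi$ is ramified at $x$. This proves (1).

In case (2), a given curve $Y\neq\Delta$ is not contained in the fibre product of a general projection to $\mathbb P^1$. So there are no $\beta$-special points. ∎

Torsion points have height zero. Therefore Theorem 1.1 and Corollary 1.2 also bound the torsion points, under any Abel–Jacobi embedding, on every curve of genus at least two that cannot be defined over the algebraic closure of the prime field.
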